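\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=158mm,textheight=240mm,centering]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.15em}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\tC}{\widetilde C}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\title[Integer distance sets in space]{Integer Distance Sets in Space:\\
Diagonal Descent, Three Exceptional Curves,\\and the Order of the Minimum Diameter}
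\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\cI(d,N)$ be the largest size of a non-collinear subset of $\R^d$ whose
distances are all integers not exceeding $N$. Greenfeld, Iliopoulou, and Peluse
found the order of $\log\cI(2,N)$; for $d\geqslant3$ only polynomial upper bounds
were known. We settle the three-dimensional case:
\[
 \cI(3,N)=N^{\Theta(1/\log\log N)}.
\]
A monomial lifting and a descent driven by the diagonal place every integer
distance set on few curves along which the squared distance is essentially a
square. Up to M\"obius transformations, $\R^3$ contains exactly three such curves:
the circle, a trefoil of degree six, and a rational curve of degree ten. All but
$(\log N)^{O(1)}$ points of an integer distance set in $\R^3$ lie on one such curve,
or on a M\"obius image of a circle together with its axis. The same list governs
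the space curves that carry infinite rational distance sets. In every fixed
dimension we prove $\cI(d,N)\leqslant N^{1/4}(\log N)^{O(1)}$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A set $S\subset\R^d$ is an \emph{integer distance set} if $|x-y|\in\Z$ for all
$x,y\in S$. For $d\geqslant2$, put
\begin{equation}\label{eq:I}
 \cI(d,N):=\max\left\{|S|\ \bigg|\
 \begin{array}{l}
 S\subset\R^d\text{ is a non-collinear integer distance set},\\
 \operatorname{diam}S\leqslant N
 \end{array}\right\}.
\end{equation}
Collinear sets are excluded because they can have $N+1$ points. We always take
$N\geqslant16$. Implied constants depend only on $d$ unless we say otherwise.

Anning and Erd\H os showed that a non-collinear integer distance set is finite
\cite{AE}. Estimating \eqref{eq:I} amounts to the classical problem of the minimum
diameter of an integral point set; see \cite[Section~5.11]{BMP} for the plane and
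\cite{KL} for higher dimensions. Constructions with $N^{c/\log\log N}$ points are
known \cite{HKM}. In the plane, Solymosi proved $\cI(2,N)=O(N)$ \cite{Sol}, and
Greenfeld, Iliopoulou, and Peluse \cite{GIP} obtained the matching bound
$\cI(2,N)\leqslant N^{O(1/\log\log N)}$. They showed that a planar integer distance
set is either of polylogarithmic size or almost contained in one line or circle.

Much less is known for $d\geqslant3$. Eppstein \cite{Epp} recently asked how the
quantitative planar results extend to higher dimensions. He extended Erd\H os's
bound, obtaining $2(d+1)(N+1)^d+d+1$ when some $d+1$ affinely independent points of
the set have diameter $N$. To our knowledge, no sublinear bound for $\cI(d,N)$ was
known for any $d\geqslant3$. There is also a new obstacle. Qiu \cite{Qiu} found
infinite rational distance sets on curves in $\R^3$ that are neither lines nor
circles.

Our plan of proof has a parallel in Li's work on equidistant affine subspaces \cite{Li}.
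There a finite configuration is lifted by monomials and enlarged to an algebraic set
of controlled degree. That set is cut into pieces, and the behaviour of the distance
near the diagonal forces a strict descent on each piece. Our argument has similar steps, with
integrality in place of a fixed distance. The use of about $\log\log N$ distance
functions at once is due to \cite{GIP}, and the determinant estimate is in the manner
of Bombieri and Pila \cite{BP}. The descent stops at certain curves, and the main new
step is their classification in $\R^3$.

\subsection{The extremal order in dimension three}
\begin{theorem}[Sharp order]\label{thm:main}
There are absolute constants $c_1,c_2>0$ such that, for all large $N$,
\begin{equation}\label{eq:main}
 N^{c_1/\log\log N}\leqslant\cI(3,N)\leqslant N^{c_2/\log\log N}.
\end{equation}
The least diameter of an $n$-point integer distance set spanning $\R^3$ is
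$n^{\Theta(\log\log n)}$.
\end{theorem}
The lower bound in \eqref{eq:main} is classical; the upper bound is new.

\subsection{Three exceptional curves}
Let $q(x,y)=\sum_i(x_i-y_i)^2$ on $\CC^d\times\CC^d$. A \emph{real curve} is an
irreducible algebraic curve $C\subset\CC^d$ with infinitely many real points, and
$\tC$ is its smooth projective model. A pair $(C_1,C_2)$ of real curves is
\emph{Pythagorean} if, in the divisor of $q$ on $\tC_1\times\tC_2$, every component
other than a fibre of one of the two projections has even multiplicity. This holds,
for instance, if $q=f(x)g(y)h(x,y)^2$ for rational functions $f,g,h$. A single curve
$C$ is \emph{Pythagorean} if $(C,C)$ is.

The notion is M\"obius invariant. We identify $\R^3\cup\{\infty\}$ with the unit
sphere $\mathbb S^3\subset\R^4=\CC^2$, and \emph{we count lines as circles}. With
$\alpha=\cos\theta$ and $\beta=\sin\theta$, define two curves in $\mathbb S^3$ by
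\begin{align}
 K_6:\quad&\theta\longmapsto\frac1{\sqrt5}\bigl(2e^{2i\theta},e^{3i\theta}\bigr),
 \label{eq:K6}\\
 K_{10}:\quad&\theta\longmapsto
 \frac{\bigl(\alpha(\alpha^4-\beta^2),\ \beta(\beta^4-\alpha^2),\
 \sqrt2\,\alpha\beta(\alpha^2-\beta^2),\ \sqrt6\,\alpha\beta\bigr)}{1+\alpha^2\beta^2}.
 \label{eq:K10}
\end{align}

\begin{theorem}[Classification]\label{thm:class}
A real curve in $\R^3$ is Pythagorean if and only if it is a circle or a M\"obius
image of $K_6$ or $K_{10}$.
\end{theorem}

The trefoil $K_6$ is Qiu's three-dimensional example \cite{Qiu}. We have not found
$K_{10}$ in the literature. Solymosi and de Zeeuw proved that lines and circles are
the only irreducible plane curves containing infinite rational distance sets
\cite{SdZ}. The spatial version is as follows.

\begin{corollary}\label{cor:rational}
A real curve in $\R^3$ that contains an infinite set with rational distances is a
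circle or a M\"obius image of $K_6$ or $K_{10}$. All three types occur.
\end{corollary}

\subsection{The structure of large sets}
Two circles are \emph{conjugate} if a M\"obius transformation takes them to a round
circle and its axis.

\begin{theorem}[Structure]\label{thm:structure}
Let $S\subset\R^3$ be an integer distance set of diameter at most $N$. Then all but
$(\log N)^{O(1)}$ points of $S$ lie on one circle, on one pair of conjugate circles,
or on one M\"obius image of $K_6$ or $K_{10}$.
\end{theorem}

\subsection{Arbitrary dimension}
\begin{theorem}[Covering and a uniform exponent]\label{thm:all}
Every integer distance set in $\R^d$ of diameter at most $N$ is covered by
$(\log N)^{O(1)}$ points and Pythagorean curves of total degree $(\log N)^{O(1)}$.
Moreover,
\begin{equation}\label{eq:quarter}
 \cI(d,N)\leqslant N^{1/4}(\log N)^{O(1)}.
\end{equation}
\end{theorem}
For $d\geqslant4$ we do not reach the lower bound $N^{c/\log\log N}$.

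\subsection{Organization}
Section~\ref{sec:model} sets up the projective model.
Sections~\ref{sec:lift}--\ref{sec:descent} carry out the lifting and the descent.
Sections~\ref{sec:null}--\ref{sec:explicit} prove Theorem~\ref{thm:class}, and
Section~\ref{sec:pairs} proves Theorem~\ref{thm:structure}.
Section~\ref{sec:count} counts points on a Pythagorean curve and completes
Theorems~\ref{thm:main} and~\ref{thm:all}. Section~\ref{sec:rational} treats rational
distances, and Section~\ref{sec:discussion} lists what is left open.

\section{A light-cone model}\label{sec:model}
Give $W=\R^{d+2}$ the form $\ip XY=X_0Y_0-\sum_{i\geqslant1}X_iY_i$, extended
bilinearly to $W_\CC$. The map
\begin{equation}\label{eq:iota}
 \iota(x)=\bigl(q(x,0)+1,\ 2x,\ q(x,0)-1\bigr)
 \quad\text{satisfies}\quad \ip{\iota(x)}{\iota(y)}=2q(x,y).
\end{equation}
It identifies $\R^d\cup\{\infty\}$ with the real points of the null quadric in
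$\PP(W_\CC)$, that is, with $\mathbb S^d$ through $y\mapsto(1,y)$. M\"obius
transformations correspond to linear isometries of $W$.

For a real curve $C$, the map $\iota$ induces a morphism $X:\tC\to\PP(W_\CC)$,
birational onto its image. Put $M=X^*\cO(1)$; then
$\deg C\leqslant\deg M\leqslant2\deg C$. The linear span $V_C$ of the image is defined
over $\R$. It contains a real vector of positive square, so it is nondegenerate. We
have $\dim V_C\geqslant3$, with equality exactly for circles. For two real curves, the
kernel
\[
 B(x,y)=\ip{X_1(x)}{X_2(y)}
\]
is a section of $M_1\boxtimes M_2$, and $\dv B-\dv q$ is a sum of fibres. When
$C_1=C_2=C$, the tensor $B\in H^0(M)\otimes H^0(M)$ has rank $\dim V_C$.

A \emph{generic} point of a curve is one outside a suitable finite set. We write $X'$
for the derivative of a local lift of $X$. At a smooth real point of $C$ the tangent
vector is real and nonzero, so $\ip{X'}{X'}\ne0$ there, and hence generically.

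\begin{lemma}[The square root]\label{lem:sqrt}
Let $C$ be Pythagorean. There are a line bundle $L$ with $L^2\cong M$ and an
antisymmetric $Q\in H^0(L)\otimes H^0(L)$ with $B=Q^2$. The divisor $\Gamma=\dv Q$
contains no fibre, and contains the diagonal with multiplicity one. Put $n=\deg L$. If
$C$ is not a circle, then $n\geqslant3$, and $n=3$ only if $C$ is rational.
\end{lemma}
\begin{proof}
If $B(x_0,\cdot)$ vanished identically, then $X(x_0)$ would lie in the radical of
$V_C$. So $\dv B$ contains no fibre, and $\dv B=2\Gamma$ for some $\Gamma$. The
restriction of $\cO(\Gamma)$ to $\tC\times\{y\}$ is one of the finitely many square
roots of $M$, and is therefore independent of $y$. Call it $L$. The seesaw principle
and the symmetry of $\Gamma$ give $\cO(\Gamma)\cong L\boxtimes L$. Thus $B=Q^2$ with
$Q(y,x)=\pm Q(x,y)$. Since $\ip{X'}{X'}\not\equiv0$, the kernel $B$ vanishes to order
exactly two on the diagonal. Hence $Q$ vanishes there to order one, and the sign is
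negative.

The rank of $Q$ is even. If it is two, then $B$ has rank at most three and $C$ is a
circle. Otherwise $h^0(L)\geqslant4$. Finally $h^0(L)\leqslant n+1$, with strict
inequality in positive genus.
\end{proof}

\section{A monomial lifting of the distances}\label{sec:lift}
Fix an integer distance set $S\subset\R^d$ of diameter at most $N$. Write
$q_a=q(\cdot,a)$ and $\lambda=\log_2(4N)$. For $\delta\geqslant1$, let $k=k(\delta)$ be
the least positive integer with
\begin{equation}\label{eq:k}
 2^k\geqslant2\delta(3k\lambda)^d.
\end{equation}
Minimality gives $2^k<4\delta(3k\lambda)^d$, so $2^k=O(\delta^2\lambda^{2d})$.

We say that $a_1,\ldots,a_k$ are \emph{independent on} an irreducible variety
$Z\subset\CC^d$ if the $q_{a_i}$ are nonzero on $Z$ and no nonempty subproduct of them
is a square in $\CC(Z)$. We shall use Chardin's bound \cite{Cha}: if $Z$ has dimension
$m$ and degree at most $\delta$, the polynomials of degree at most $\nu$ restrict to a
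space of functions on $Z$ of dimension at most $\delta\binom{\nu+m}{m}$.

\begin{proposition}[An algebraic section through the configuration]\label{prop:lift}
Let $Z\subset\CC^d$ be irreducible, of positive dimension and of degree at most
$\delta$. Suppose that $a_1,\ldots,a_k\in S$ are independent on $Z$, where
$k=k(\delta)$. Then some polynomial of degree $(\delta\lambda)^{O(1)}$ vanishes on
$S\cap Z$ but not on $Z$.
\end{proposition}
\begin{proof}
Lift each $x\in S$ to the integer vector with coordinates
\[
 f_I(x)=\prod_{i\in I}|x-a_i|\qquad(I\subset\{1,\ldots,k\}).
\]
Consider first a ball $D$ of radius $r$ whose centre $c\in S$ satisfies
$|c-a_i|\geqslant6r$ for all $i$. For $z\in\CC^d$ of Hermitian norm at most $2r$,
\[
 \bigl|q_{a_i}(c+z)-|c-a_i|^2\bigr|\leqslant\tfrac79|c-a_i|^2.
\]
So each $f_I$ extends holomorphically to this complex ball, with modulus at most
$(2N)^k$. Put $\nu=\lfloor2k\lambda\rfloor+1$. By Cauchy's estimates, $f_I$ differs on
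$D$ from its Taylor polynomial of degree $\nu$ by at most $(2N)^k2^{-\nu}$.

We claim that the lifts of the points of $S\cap Z\cap D$ do not span $\Q^T$, where
$T=2^k$. Otherwise $T$ of them form a nonsingular integer matrix $A$. Replacing each
$f_I$ by its Taylor polynomial gives a matrix of rank at most
$\delta(\nu+1)^d\leqslant T/2$, by Chardin's bound and \eqref{eq:k}. Hence at least
half of the singular values of $A$ are at most $T(2N)^k2^{-\nu}=2^{k\lambda-\nu}$. All
of them are at most $TN^k\leqslant2^{k\lambda}$. This gives
$|\det A|\leqslant2^{T(k\lambda-\nu/2)}<1$, a contradiction.

So $\sum_Ic_If_I=0$ on $S\cap Z\cap D$ for some integers $c_I$, not all zero. The
product
\[
 P_D=\prod_{\varepsilon\in\{\pm1\}^k}\ \sum_Ic_I\prod_{i\in I}\varepsilon_i\sqrt{q_{a_i}}
\]
is a polynomial of degree at most $k2^k$ that vanishes on $S\cap Z\cap D$. By
independence, the $2^k$ products of square roots are linearly independent over
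$\CC(Z)$. So no factor is zero, and $P_D$ does not vanish on $Z$.

Now sort the points of $S\setminus\{a_1,\ldots,a_k\}$ by a nearest $a_i$ and by the
interval $[2^j,2^{j+1})$ containing the distance to it. There are at most $k\lambda$
classes. A maximal $2^j/6$-separated subset of a class has at most $25^d$ points. The
balls of radius $2^j/6$ about these points cover the class and are of the kind just
treated. The product of all the $P_D$ and of $q_{a_1},\ldots,q_{a_k}$ is the required
polynomial.
\end{proof}

\section{Descent through the diagonal}\label{sec:descent}
It remains to find independent points. In dimension at least two, the behaviour of $q$
on the diagonal supplies them.

\begin{lemma}[The diagonal obstruction]\label{lem:diagonal}
Let $Z\subset\CC^d$ be irreducible, stable under complex conjugation, and of dimension
at least two. Any distinct smooth real points $a_1,\ldots,a_k$ of $Z$ are independent
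on $Z$.
\end{lemma}
\begin{proof}
Take a subproduct containing $q_{a_i}$, and work in the local ring of $Z$ at $a_i$. The
other factors are units, because distinct real points have positive distance. The
tangent space at $a_i$ is defined over $\R$, so the initial form of $q_{a_i}$ is a
quadratic form of rank $\dim Z\geqslant2$. Such a form is not a square. Hence the
subproduct is not a square in the local ring. That ring is integrally closed, so the
subproduct is not a square in $\CC(Z)$.
\end{proof}

\begin{lemma}[Odd zeros on curves]\label{lem:odd}
Let $(C_1,C_2)$ be a pair of real curves of degree at most $\delta$ that is not
Pythagorean. Among any $c\delta^3k$ real points of $C_2$, where $c$ is an absolute
constant, one can find $a_1,\ldots,a_k$ with the following property. Each $q_{a_j}$ has
a zero of odd order on $\tC_1$ at which $q_{a_1},\ldots,q_{a_{j-1}}$ are finite and
nonzero. In particular, $a_1,\ldots,a_k$ are independent on $C_1$.
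\end{lemma}
\begin{proof}
Let $\Sigma$ be the reduced union of the components of $\dv B$ that are not fibres, and
let $\Sigma_0$ be one of odd multiplicity. Both projections of $\Sigma$ have degree at
most $2\delta$. The Castelnuovo--Severi inequality \cite[Exercise~V.1.9]{Har} gives
$\Sigma^2\leqslant8\delta^2$, and $\tC_1$ has genus at most $\delta^2$.

Differentiating a local equation of $\Sigma$ in the first variable gives a section of
$\cO(\Sigma)\otimes\mathrm{pr}_1^*K_{\tC_1}$ on $\Sigma$. It vanishes on no component,
so it has $O(\delta^3)$ zeros. These zeros are the points where $\Sigma$ is singular or
ramified over $\tC_2$. Lift the given points to $\tC_2$ and discard those lying under a
zero.

Let $F\subset\tC_1$ consist of the points at infinity and the points $x$ with
$\{x\}\times\tC_2\subset\dv B$. Then $|F|\leqslant3\delta$. If $a$ was not discarded,
$(x,a)\in\Sigma_0$, and $x\notin F$, then $q_a$ has odd order at $x$. Having chosen
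$a_1,\ldots,a_{j-1}$, add the zeros of the corresponding $q_{a_i}$ to $F$. The enlarged
set has $O(\delta k)$ points, and each is paired by $\Sigma_0$ with at most $2\delta$
points of $\tC_2$. So some remaining $a_j$ has its nonempty $\Sigma_0$-fibre disjoint
from this set.
\end{proof}

\begin{corollary}\label{cor:light}
If a pair $(C_1,C_2)$ of real curves of degree at most $\delta$ is not Pythagorean,
then $\min\{|S\cap C_1|,|S\cap C_2|\}\leqslant(\delta\lambda)^{O(1)}$.
\end{corollary}
\begin{proof}
If $|S\cap C_2|\geqslant c\delta^3k(\delta)$, apply Lemma~\ref{lem:odd},
Proposition~\ref{prop:lift} with $Z=C_1$, and B\'ezout's theorem.
\end{proof}

\begin{proof}[Proof of the covering statement in Theorem~\ref{thm:all}]
Let $Z\subset\CC^d$ be irreducible, of positive dimension and degree $\delta$, and not
a Pythagorean curve. We claim that a polynomial $P$ of degree $(\delta\lambda)^{O(1)}$
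vanishes on $S\cap Z$ but not on $Z$.

If $Z\ne\overline Z$, the real points of $Z$ lie on $\overline Z$. This variety is cut
out by polynomials of degree at most $\delta$, and one of them will do. Suppose that
$Z=\overline Z$. Some polynomial of degree at most $\delta$ vanishes on the singular
locus but not on $Z$: project $Z$ finitely and birationally onto a hypersurface, and
take a partial derivative of its equation. If $S$ contains fewer than $k(\delta)$
smooth points of $Z$, multiply this polynomial by one linear factor for each of them.
Otherwise there are two cases. If $\dim Z\geqslant2$, use Lemma~\ref{lem:diagonal} and
Proposition~\ref{prop:lift}. If $\dim Z=1$, then $Z$ is a real curve, and
Corollary~\ref{cor:light} with $C_1=C_2=Z$ lets us take a product of linear factors.
This proves the claim.

The components of $Z\cap\{P=0\}$ have smaller dimension and total degree at most
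$\delta\deg P$. Start from $Z=\CC^d$ and repeat on each component. After at most $d$
rounds only points and Pythagorean curves remain, of total degree $\lambda^{O(1)}$.
\end{proof}

\section{Null lines and a degree bound}\label{sec:null}
In Sections~\ref{sec:null}--\ref{sec:pairs} we take $d=3$, so $\dim W=5$. A
\emph{null line} is the projectivization of a totally isotropic plane
$\Pi\subset W_\CC$. The quotient $\Pi^\perp/\Pi$ is nondegenerate of dimension one.
Consequently,
\begin{equation}\label{eq:triangle}
 \text{every null vector orthogonal to }\Pi\text{ lies in }\Pi.
\end{equation}
A null line is \emph{normal} to $C$ at $x$ if it passes through $X(x)$ and is
orthogonal to $X'(x)$. For generic $x$, the space $\{X(x),X'(x)\}^\perp/X(x)$ is a
nondegenerate plane, so there are exactly two normal null lines at $x$.

\begin{lemma}[Double components]\label{lem:double}
Let $C_1,C_2$ be real curves. Let $\Sigma_0$ be a component of $\dv B$ of multiplicity
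at least two, other than a fibre and, if $C_1=C_2$, other than the diagonal. Then its
multiplicity is exactly two. For generic $(x,y)\in\Sigma_0$, the points $X_1(x)$ and
$X_2(y)$ span a null line that is normal to $C_1$ at $x$ and to $C_2$ at $y$.
\end{lemma}
\begin{proof}
At such a point $X_1(x)\ne X_2(y)$, and $B$ vanishes together with its first
derivatives. So the two vectors span a totally isotropic plane $\Pi$, and
$X_1',X_2'\in\Pi^\perp$. As $\Pi^\perp/\Pi$ has dimension one,
\[
 (\partial_x\partial_yB)^2=\ip{X_1'}{X_2'}^2=\ip{X_1'}{X_1'}\ip{X_2'}{X_2'}\ne0.\qedhere
\]
\end{proof}

For the rest of this section, let $C$ be Pythagorean and not a circle. Keep the
notation $Q,\Gamma,n$ of Lemma~\ref{lem:sqrt}.

\begin{lemma}[The zeros of the square root]\label{lem:zeros}
The curve $C$ spans $W$, and $\Gamma$ is reduced. The two normal null lines are given
by rational maps $x\mapsto\ell_\pm(x)$, which complex conjugation exchanges. There is
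an integer $m\geqslant2$ with $n=2m-1$ such that, for generic $y$:
\begin{enumerate}
\item the zeros of $Q(\cdot,y)$ are simple, and are the points of the curve on
$\ell_+(y)\cup\ell_-(y)$;
\item each of these two lines contains exactly $m$ points of the curve, and is normal
to it at each of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $n\geqslant3$, the divisor $\Gamma$ has a component other than the diagonal.
Lemma~\ref{lem:double} shows that $\Gamma$ is reduced. It also gives a totally
isotropic plane $\Pi\subset V_C$ with $X'\in\Pi^\perp\setminus\Pi$. Since $V_C$ is
nondegenerate, $\dim V_C-2=\dim(\Pi^\perp\cap V_C)\geqslant3$.

Trivialize $L$ by a rational section, and differentiate with respect to a nonconstant
rational function. On the diagonal,
\[
 \ip{X'}{X'}=\partial_x\partial_y(Q^2)=-2(\partial_xQ)^2,
\]
which is a square in $\CC(C)$. Hence the plane $\{X,X'\}^\perp/X$ has square
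discriminant over $\CC(C)$. Its two isotropic directions are therefore defined over
$\CC(C)$, and this gives $\ell_\pm$. At a generic real point the plane is negative
definite, so the two lines are complex conjugate. As there are infinitely many such
points, $\ell_-(\bar x)=\overline{\ell_+(x)}$ identically.

Because $\Gamma$ contains no fibre, the zeros of $Q(\cdot,y)$ are generic when $y$ is.
By Lemma~\ref{lem:double}, each zero $x\ne y$ lies on $\ell_+(y)$ or $\ell_-(y)$, and
that line is normal at $x$. Conversely, a point on either line is orthogonal to $X(y)$.
The number of points on each line is generically constant, and the two numbers agree
when $y$ is real. Call the common value $m$. The lines meet only in $X(y)$, so
$n=2m-1$.
\end{proof}

The next argument refines the classical fact that a pencil of coprime polynomials
cannot contain four squares.

\begin{proposition}[Squares in a pencil]\label{prop:pencil}
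The curve $C$ is rational, and $m\in\{2,3\}$. Moreover, let $\ell=\ell_\pm(y)$ with $y$
generic. If $z\in\ell$ and $\ip z{X(\cdot)}$ has even divisor, then $z$ lies on
$X(\tC)$.
\end{proposition}
\begin{proof}
Let $x_1,\ldots,x_m$ be the points of the curve on $\ell$. By \eqref{eq:triangle}, they
are the only common zeros of $Q(x_i,\cdot)$ and $Q(x_j,\cdot)$ when $i\ne j$. All zeros
are simple, so the rational function
\[
 \psi=\frac{B(x_1,\cdot)}{B(x_2,\cdot)}
\]
has degree $2n-2m=2(m-1)$. For $z\in\ell\setminus\{X(x_2)\}$, the quotient
$\ip z{X(\cdot)}/B(x_2,\cdot)$ is a polynomial of degree one in $\psi$. Different
points $z$ give polynomials with different roots. For $z=X(x_i)$ with $i\ne2$, this
quotient is the square of $Q(x_i,\cdot)/Q(x_2,\cdot)\in\CC(C)$.

These $m-1$ square roots generate an extension of $\CC(\psi)$ of degree $2^{m-1}$
inside $\CC(C)$. Therefore
\begin{equation}\label{eq:divides}
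 2^{m-1}\mid2(m-1),
\end{equation}
which forces $m\in\{2,3\}$. In both cases the two sides of \eqref{eq:divides} are
equal, so the square roots generate $\CC(C)$. One or two square roots of linear
polynomials generate the function field of a line or a conic. Hence $C$ is rational.

On a rational curve, a function with even divisor is a square. A further point $z$ as
in the statement would thus give a subfield of degree $2^m>2(m-1)$ over $\CC(\psi)$,
which is impossible.
\end{proof}

\section{Determination of the exceptional curves}\label{sec:explicit}
\subsection{Two distance identities}
Put $h=(\theta-\varphi)/2$. From $\sin h\,(\sin3h+\sin h)=\sin^22h$, the
parametrization $y(\theta)$ in \eqref{eq:K6} satisfies
\begin{equation}\label{eq:id6}
 |y(\theta)-y(\varphi)|^2=\tfrac45(4\sin^22h+\sin^23h)=\tfrac45(\sin3h+2\sin h)^2.
\end{equation}
This is Qiu's identity \cite{Qiu}. The parametrization by $e^{i\theta}$ is birational,
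so $K_6$ is Pythagorean. It clearly spans $W$.

For $K_{10}$, let $Y(\theta)\in W$ have the denominator of \eqref{eq:K10} as its zeroth
coordinate and the numerator as its other four. Put
\[
 (u_1,u_2,u_3)=(\cos\theta\cos\varphi,\ \sin\theta\sin\varphi,\ -1),\qquad
 H=\sum_iu_i^2-\sum_{i<j}u_iu_j.
\]
We claim that
\begin{equation}\label{eq:id10}
 \ip{Y(\theta)}{Y(\varphi)}=-(u_1+u_2+u_3)H^2=2\sin^2h\cdot H^2.
\end{equation}
With $p=\sum_iu_i^2$, expansion of
$(\sum_iu_i)H^2=(\sum_iu_i^3-3u_1u_2u_3)H$ gives
\begin{equation}\label{eq:expand}
 \Bigl(\sum_iu_i\Bigr)H^2=-4u_1u_2u_3\,p
 +\sum_{\mathrm{cyc}}u_1\bigl(u_1^2p-u_2^4-u_3^4+3u_2^2u_3^2\bigr).
\end{equation}
Let $v=(\cos^2\theta,\sin^2\theta,-1)$, and define $v'$ likewise from $\varphi$. Then
$u_i^2=v_iv_i'$ and $\sum_iv_i=\sum_iv_i'=0$. Eliminating $v_1$ and $v_1'$ shows that
\[
 u_1^2p-u_2^4-u_3^4+3u_2^2u_3^2=(v_1^2+v_2v_3)(v_1'^2+v_2'v_3'),
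\]
and the same holds cyclically. Also $p=\frac12(v_1-v_2)(v_1'-v_2')+\frac32$.
Substitution in \eqref{eq:expand} proves \eqref{eq:id10}. Taking $\theta=\varphi$ shows
that $K_{10}$ lies in $\mathbb S^3$.

The five coordinates of $Y$ are linearly independent, as their parities in $\alpha$ and
$\beta$ show. They are given by quintic forms on the conic $\alpha^2+\beta^2=1$, and
the image spans $\PP^4$, so it has degree at least four. Hence the parametrization has
degree at most two onto its image. If that degree were two, the second preimage of a
generic real point would also be real. But $H>0$ for real parameters, so the
parametrization is injective on them. It is therefore birational, and $K_{10}$ is
Pythagorean by \eqref{eq:id10}.

\begin{lemma}[Recognition]\label{lem:recognition}
Let $y_1(\theta)$ and $y_2(\theta)$ parametrize arcs in $\mathbb S^3$ of two real
curves that span $W$. If
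$|y_1(\theta)-y_1(\varphi)|^2=f(\theta)f(\varphi)|y_2(\theta)-y_2(\varphi)|^2$ for some
complex-valued $f$, then the curves are M\"obius equivalent.
\end{lemma}
\begin{proof}
We have $f(\theta)f(\varphi)>0$ for distinct points, so we may take $f>0$. The families
$(1,y_1(\theta))$ and $f(\theta)(1,y_2(\theta))$ span $W$ and have the same inner
products. Hence an isometry of $W$ carries one to the other.
\end{proof}

\subsection{The case of two points on a null line}
Let $C$ be Pythagorean and not a circle, and identify $\tC$ with $\PP^1$. By
Lemma~\ref{lem:zeros},
\begin{equation}\label{eq:FG}
 Q(s,t)=(s-t)F(s,t)G(s,t),
\end{equation}
where the zeros of $F(\cdot,t)$ and $G(\cdot,t)$ are the $m-1$ points other than $t$ on
$\ell_+(t)$ and $\ell_-(t)$, respectively. The coefficient matrix of $Q^2$ has rank
$\dim V_C=5$.

\begin{proposition}\label{prop:six}
If $m=2$, then $C$ is a M\"obius image of $K_6$.
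\end{proposition}
\begin{proof}
Since $\Gamma$ contains no fibre, $F$ and $G$ have bidegree $(1,1)$. They define the
graphs of distinct nontrivial automorphisms $\sigma_1,\sigma_2$ of $\PP^1$. By the
symmetry of $\Gamma$, either $\sigma_2=\sigma_1^{-1}$ or both are involutions. In the
first case $\sigma_1$ is conjugate to $t+1$ or to $\mu t$. In the second, the pair is
conjugate to $(1-t,-1-t)$ if it has a common fixed point, and to $(a/t,b/t)$ with
$ab\ne0$ otherwise. Up to a constant factor, $Q$ is accordingly
\begin{enumerate}
\item $(s-t)((s-t)^2-1)$ or $(s-t)((s+t)^2-1)$;
\item $(s-t)(st-a)(st-b)$;
\item $s^3+cs^2t-cst^2-t^3$, where $c=-1-\mu-\mu^{-1}$.
\end{enumerate}
In (i), $Q^2$ has total degree six and contains all seven monomials of degree six. Its
coefficient matrix is anti-triangular of rank seven.

In (ii), $Q^2=(s-t)^2\sum_{j=0}^4c_j(st)^j$ with $c_0c_4\ne0$. The coefficient matrix
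splits according to the parity of the exponents. The block on $\{0,2,4,6\}$ has
determinant $c_0^2c_4^2$, and the principal minor on $\{1,5\}$ is $4c_0c_4$. The rank
is at least six.

In (iii), the matrix is anti-diagonal with entries
\[
 1,\quad2c,\quad c^2-2c,\quad-2(1+c^2),\quad c^2-2c,\quad2c,\quad1.
\]
It has rank five only for $c=2$. Then $Q=(s-t)(s^2+3st+t^2)$, and the second factor
meets the diagonal exactly at $0$ and $\infty$. Complex conjugation on $\tC$ therefore
preserves $\{0,\infty\}$. If it fixed both points, we could rescale the parameter to
make the real locus $\R\cup\{\infty\}$. The anti-diagonal matrix would then give a real
totally isotropic plane in $W$, which does not exist. So conjugation swaps the two
points, and we can rescale to make the real locus the unit circle. For $s=e^{i\theta}$
and $t=e^{i\varphi}$,
\[
 Q^2=-4(st)^3(\sin3h+2\sin h)^2.
\]
Now apply \eqref{eq:id6} and Lemma~\ref{lem:recognition}.
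\end{proof}

\subsection{The case of three points on a null line}
\begin{proposition}\label{prop:ten}
If $m=3$, then $C$ is a M\"obius image of $K_{10}$.
\end{proposition}
\begin{proof}
The maps $\ell_+$ and $\ell_-$ are conjugate, so they have the same degree onto their
images. If the images coincided, Lemma~\ref{lem:zeros}(ii) would make $m$ twice that
degree. As $m=3$, the images differ, and the points of the curve on a generic line
$\ell_\pm(t)$ form a fibre of $\ell_\pm$. Thus $F$ and $G$ in \eqref{eq:FG} are
symmetric of bidegree $(2,2)$.

Choose the coordinate on $\tC$ so that the real locus is $\PP^1(\R)$. Then
$\overline G$ is a multiple of $F$. Let $\xi(t)=(1,t,t^2)$, and give $\CC^3$ the real
symmetric form with $(\xi(s),\xi(t))=(s-t)^2$. Write $F(s,t)=(F\xi(s),\xi(t))$ for a
self-adjoint operator $F$, and likewise for $G$.

Take a generic fibre $\{s_1,s_2,s_3\}$ of $\ell_+$, and put $\xi_i=\xi(s_i)$ and
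$g_i=G(s_i,\cdot)$. Up to a constant,
\[
 Q(s_i,t)=(t-s_1)(t-s_2)(t-s_3)\,g_i(t).
\]
The quadratics $g_i$ are pairwise coprime by \eqref{eq:triangle}. The three points
$X(s_i)$ are collinear, so $\sum_ic_ig_i^2=0$ with all $c_i\ne0$. The $g_i$ are
linearly independent. Otherwise $g_3$ would be a combination of $g_1$ and $g_2$ with
nonzero coefficients, and the relation would make $g_1/g_2$ constant. Hence the vectors
$G\xi_i$ form a basis, and $G$ is invertible.

The nonzero quadratic form $\eta\mapsto\sum_ic_i(G\xi_i,\eta)^2$ vanishes on the conic
$(\eta,\eta)=0$, so it is a multiple of $(\eta,\eta)$. It follows that the basis
$G\xi_1,G\xi_2,G\xi_3$ is orthogonal. In particular, $(G^2\xi(s),\xi(t))$ vanishes on
the reduced curve $F(s,t)=0$. So $G^2$ is a nonzero multiple of $F$. Symmetrically,
$F^2$ is a nonzero multiple of $G$. Thus $G^3$ is a scalar, and after rescaling we have
$G^3=1$ and $F=G^{-1}$. Computing in the orthogonal basis,
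\[
 \tr G=\tr G^{-2}=\sum_i\frac{(G^{-1}\xi_i,G\xi_i)}{(G\xi_i,G\xi_i)}
 =\sum_i\frac{(\xi_i,\xi_i)}{(G\xi_i,G\xi_i)}=0.
\]
The eigenvalues of $G$ are therefore the three cube roots of unity $1,\omega,\omega^2$.

We have $\overline G=\kappa G^{-1}$ with $\kappa^3=1$. Complex conjugation then maps
the $\mu$-eigenline of $G$ to the $\kappa\mu$-eigenline. It is an involution, so
$\kappa=1$ and all three eigenlines are real. They are also mutually orthogonal. In
suitable real eigen-coordinates, the form is a multiple of
$\xi_1\eta_1+\xi_2\eta_2-\xi_3\eta_3$, and the real conic is
$(\cos\theta,\sin\theta,1)$. Up to a factor $f(\theta)f(\varphi)$, we obtain
\[
 Q^2=(u_1+u_2+u_3)(u_1+\omega u_2+\omega^2u_3)^2(u_1+\omega^2u_2+\omega u_3)^2
 =(u_1+u_2+u_3)H^2.
\]
Now apply \eqref{eq:id10} and Lemma~\ref{lem:recognition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Lines are Pythagorean, and hence so are all circles. The curves $K_6$ and $K_{10}$ are
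Pythagorean by \eqref{eq:id6} and \eqref{eq:id10}. Propositions~\ref{prop:pencil},
\ref{prop:six}, and~\ref{prop:ten} give the converse.
\end{proof}

\section{Pairs of curves and the structure theorem}\label{sec:pairs}
\begin{proposition}\label{prop:pairs}
Let $C_1\ne C_2$ be Pythagorean curves in $\R^3$ that form a Pythagorean pair. Then
they are conjugate circles. No three distinct Pythagorean curves in $\R^3$ form
pairwise Pythagorean pairs.
\end{proposition}
\begin{proof}
Write $V_i=V_{C_i}$. Suppose first that $\dv B$ has a component $\Sigma_0$ that is not
a fibre. By Lemma~\ref{lem:double}, for generic $(x,y)\in\Sigma_0$ the point $X_2(y)$
lies on a null line normal to $C_1$ at $x$.

If $C_1$ is a circle, every such line passes through one of the two null directions
$v,\bar v$ of the plane $V_1^\perp$. So one of them is orthogonal to infinitely many
$X_2(y)$, and hence to $V_2$. As $V_2$ is real, both are. Then $V_2\subset V_1$ and
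$C_2=C_1$, a contradiction. By symmetry, $C_2$ is not a circle either. So both curves
span $W$, and $\dv B$ contains no fibre. Thus $\ip{X_2(y)}{X_1(\cdot)}$ has even
divisor. Proposition~\ref{prop:pencil} now puts the generic point $X_2(y)$ on
$X_1(\tC_1)$, again a contradiction.

Hence $\dv B$ is a sum of fibres, so $B=f(x)g(y)$ and the pairing of $V_1$ with $V_2$
has rank one. This rank is at least $\dim V_1+\dim V_2-5$. Therefore both curves are
circles, and $V_1^\perp\subset V_2$. The negative definite planes $V_1^\perp$ and
$V_2^\perp$ are thus orthogonal. An isometry of $W$ turns them into the coordinate
planes $\{1,2\}$ and $\{3,4\}$. The circles become two great circles in orthogonal
planes, which project stereographically to a circle and its axis. Finally, $W$ does not
contain three mutually orthogonal nondegenerate planes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
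Cover $S$ as in Section~\ref{sec:descent}. By Theorem~\ref{thm:class}, each curve in
the cover has degree at most ten. Call a curve heavy if it contains more points of $S$
than the bound of Corollary~\ref{cor:light} for $\delta=10$. Any two heavy curves form
a Pythagorean pair. By Proposition~\ref{prop:pairs}, either there is at most one heavy
curve, or there are exactly two and they are conjugate circles. The rest of the cover
contains $(\log N)^{O(1)}$ points of $S$.
\end{proof}

\section{Counting on a Pythagorean curve}\label{sec:count}
We return to arbitrary $d$. We use the divisor bound
$\tau(R)\leqslant\exp(O(\log H/\log\log H))$ for $1\leqslant R\leqslant H^{O(1)}$.

\subsection{Rational curves}
The \emph{places at infinity} of an affine curve $C$ are the points of $\tC$ that do
not map to $C$.

\begin{lemma}[Two places at infinity]\label{lem:units}
Let $C\subset\CC^r$ be an irreducible rational curve of degree $\delta$ with at least
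two places at infinity, and let $H\geqslant16$. Then $C$ contains at most
$\exp(O(\log H/\log\log H))$ points of $\Z^r\cap[-H,H]^r$. Here the constants depend
only on $r$ and $\delta$.
\end{lemma}
\begin{proof}
There are at most $\delta^2$ singular points, so we count smooth ones, and we may fix
$\delta^2+2$ of them. Consider tuples $\phi=(\phi_0,\ldots,\phi_r)$ of binary forms of
degree $\delta$ with no common zero, subject to three conditions. The image of $\phi$
contains the fixed points. The first three of these are the images of $(1:0)$, $(0:1)$,
and $(1:1)$. Finally, $\phi_0(1,0)=1$.

By B\'ezout's theorem the image of such a tuple is the closure of $C$, so $\phi$ is
birational. Hence exactly one such tuple exists. The conditions are first-order in the
language of rings. A function definable without parameters in $\CC$ is given piecewise
by finitely many rational functions over $\Q$ \cite[Section~3.2]{Mar}. So the
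coefficients of $\phi$ are rational numbers of height $H^{O(1)}$. Clearing
denominators, we take them to be integers of size $H^{O(1)}$.

The ideal generated by the $\phi_j$ contains all forms of degree $2\delta-1$. By
Cramer's rule there are an integer $R\ne0$ and integer forms $\psi_j,\chi_j$ of degree
$\delta-1$, all of height $H^{O(1)}$, with
\[
 \sum_j\psi_j\phi_j=Ra^{2\delta-1},\qquad\sum_j\chi_j\phi_j=Rb^{2\delta-1}.
\]
A smooth integer point $z$ has a unique preimage $(a:b)$, which is therefore rational.
Take $a,b$ to be coprime integers. Since $\phi_j(a,b)=z_j\phi_0(a,b)$, the two
identities show that $\phi_0(a,b)$ divides $R$. They then give
$|a|,|b|\leqslant H^{O(1)}$.

Put $c=\phi_0(1,0)\ne0$ and factor
$c^{\delta-1}\phi_0(a,b)=\prod_i(ca-\theta_ib)$. The $\theta_i$ are algebraic integers
in a field $K$ of degree at most $\delta!$, with all conjugates of size $H^{O(1)}$.
They correspond to the places at infinity, so we may assume $\theta_1\ne\theta_2$. The
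two numbers $ca-\theta_1b$ and $ca-\theta_2b$ determine $(a,b)$. Each divides
$R'=c^{\delta-1}R$ in $\cO_K$, and has all its conjugates between $H^{-O(1)}$ and
$H^{O(1)}$ in modulus.

At most $\tau(|R'|)^{[K:\Q]}$ ideals divide $R'$. Each has $(\log H)^{O(1)}$ generators
of the stated size. Indeed, if the logarithmic embeddings of two generators lie in one
unit cube, their ratio is an algebraic integer with all conjugates of modulus at most
$e$, and there are $O(1)$ of those. The divisor bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:oneplace}
A rational Pythagorean curve with only one place at infinity is a line.
\end{lemma}
\begin{proof}
That place is real, so the curve has a real polynomial parametrization $\gamma$. By
Lemma~\ref{lem:sqrt}, $|\gamma(s)-\gamma(t)|^2=P(s,t)^2$ for a real polynomial $P$. Its
leading coefficient in $s$ is a constant, which we take positive. Let $u$ be the limit
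of $\gamma(s)/|\gamma(s)|$ as $s\to+\infty$. For fixed real $t$,
\[
 P(s,t)-P(s,0)\longrightarrow-u\cdot(\gamma(t)-\gamma(0))\qquad(s\to+\infty).
\]
A polynomial in $s$ with a finite limit is constant. Setting $s=0$ gives
$|\gamma(t)-\gamma(0)|=|u\cdot(\gamma(t)-\gamma(0))|$, so the curve is a line.
\end{proof}

\begin{proposition}\label{prop:rational-count}
Let $S\subset\R^d$ be a non-collinear integer distance set of diameter at most $N$. If
$C$ is a rational Pythagorean curve of degree at most ten, then
$|S\cap C|\leqslant N^{O(1/\log\log N)}$.
\end{proposition}
\begin{proof}
We may assume $|S\cap C|>10$. Suppose first that $C$ is a line; this case is known
\cite{KW}. Take two points of $S\cap C$, with coordinates $0$ and $g>0$ on the line.
Take $y\in S\setminus C$, at distance $\eta$ from the line and with foot $t_0$. Then
$2gt_0$ is an integer, and $4g^2\eta^2$ is a positive integer at most $4N^4$. For
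$x\in S\cap C$ with coordinate $t$, the two integers $2g|x-y|\pm2g(t-t_0)$ have product
$4g^2\eta^2$ and determine $t$. The divisor bound applies.

Otherwise $C$ has at least two places at infinity, by Lemma~\ref{lem:oneplace}. Choose
an affine basis $a_0,\ldots,a_r$ of the span of $S\cap C$ from $S\cap C$. This span
contains $C$, and
\begin{equation}\label{eq:coordinates}
 z_j=q_{a_j}-q_{a_0}\qquad(1\leqslant j\leqslant r)
\end{equation}
are affine coordinates on it. On $S\cap C$ they take integer values of size at most
$N^2$. Apply Lemma~\ref{lem:units}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A non-collinear integer distance set in $\R^3$ is covered by $(\log N)^{O(1)}$ points
and Pythagorean curves. By Theorem~\ref{thm:class}, these curves are rational of degree
at most ten. Proposition~\ref{prop:rational-count} gives the upper bound.

We recall a standard construction for the lower bound; compare \cite{HKM,KL}. Let $P$
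be the product of the first $j$ primes. On a line, take the $3^j$ points with
coordinates $P^2/e-e$, where $e$ runs over the positive divisors of $P^2$. In the plane
normal to the line at the origin, add two points that form an equilateral triangle of
side $2P$ with the origin. Their distances to the points on the line are $P^2/e+e$. The
set spans $\R^3$ and has diameter at most $2P^2$, and $\log P=O(j\log j)$. This proves
the lower bound. The statement on the least diameter follows by inverting the two
bounds.
\end{proof}

\subsection{Curves of larger degree}
We use the following form of the Bombieri--Pila bound \cite[Theorem~3]{CCDN}. An
irreducible affine curve in $\CC^r$ of degree $\delta$, defined over $\Q$, contains
$O_r(\delta^3H^{1/\delta}(\log H+\delta))$ points of $\Z^r\cap[-H,H]^r$.

\begin{proof}[Proof of \eqref{eq:quarter} in Theorem~\ref{thm:all}]
Let $S$ be non-collinear. It suffices to bound $|S\cap C|$ for a Pythagorean curve $C$
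with $n=\deg L\leqslant(\log N)^{O(1)}$. If $n\leqslant3$, then $C$ is rational of
degree at most six by Lemma~\ref{lem:sqrt}, and Proposition~\ref{prop:rational-count}
applies.

Let $n\geqslant4$ and $|S\cap C|>2n$. Choose $a_1,\ldots,a_r\in S\cap C$ whose images
under $\iota$ form a basis of $V_C$; here $r\leqslant d+2$. By \eqref{eq:iota}, the map
$(q_{a_1},\ldots,q_{a_r})$ embeds $C$ as a curve $C'\subset\CC^r$ of degree $2n$. The
map $x\mapsto(|x-a_i|)_i$ sends $S\cap C$ injectively to integer points of size at most
$N$ on the preimage of $C'$ under coordinatewise squaring.

That preimage has at most $2^r$ components. A component $Y$ maps onto $C'$ with some
degree $e\leqslant2^r$. The pole order of each coordinate on $Y$ is half that of its
square, so $\deg Y=en\geqslant4$. If $Y$ is not defined over $\Q$, its integer points
lie on a different conjugate curve, and there are at most $(\deg Y)^2$ of them.
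Otherwise the quoted bound gives at most $N^{1/4}(\log N)^{O(1)}$ points.
\end{proof}

\section{Infinite rational distance sets on curves}\label{sec:rational}
\begin{proof}[Proof of Corollary~\ref{cor:rational}]
As in \cite{SdZ}, we use Faltings' theorem that a curve of genus at least two over $\Q$
has finitely many rational points \cite{Fal}. Let $S\subset C$ be infinite with rational
distances, and suppose that $C$ is not Pythagorean. Choose five points of $S$ by
Lemma~\ref{lem:odd}. Adjoining the square roots of their five functions $q_a$ gives an
irreducible Galois cover of $\tC$ of degree $32$, branched over at least five points.
Its genus $g$ satisfies $2g-2\geqslant-64+5\cdot16>0$.

In coordinates of the form \eqref{eq:coordinates}, the points of $S$ are rational, so
$C$ is defined over $\Q$. The functions $q_a$ with $a\in S$ have rational coefficients,
because all Gram matrices of differences of points of $S$ are rational. Thus the cover
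is defined over $\Q$, and $S$ lifts to infinitely many rational points on it. This
contradicts Faltings' theorem. So $C$ is Pythagorean, and Theorem~\ref{thm:class}
applies.

For the converse, a line is an example of the first type. Put
$E(\theta,\varphi)=\sin3h+2\sin h$ for $K_6$, and $E(\theta,\varphi)=H\sin h$ for
$K_{10}$. Project the curve stereographically from its point $\theta=0$. By
\eqref{eq:id6} and \eqref{eq:id10}, the distance between the images of $\theta$ and
$\varphi$ is a constant multiple of
\[
 \left|\frac{E(\theta,\varphi)}{E(\theta,0)E(\varphi,0)}\right|.
\]
This is rational whenever $e^{i\theta/2}$ and $e^{i\varphi/2}$ lie in $\Q(i)$. A
dilation removes the constant.
\end{proof}

\section{Reach of the method and open questions}\label{sec:discussion}
\subsection{Comparison with Li's argument}
In \cite{Li}, a distance condition is encoded by polynomial kernels, and the Veronese
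span of the configuration is totally isotropic for them. The condition therefore
spreads to connected Nash pieces, and a limit towards the diagonal lowers a rank on
each piece. Integrality is not a polynomial condition, so we use neither total isotropy
nor Nash pieces. Proposition~\ref{prop:lift} takes the place of the first, and
irreducible components take the place of the second. What the two arguments share is the order of the
steps and the role of the diagonal. In Lemma~\ref{lem:diagonal} the quadratic form of
$q$ on the diagonal forces descent whenever its rank is at least two. On a curve its
rank is one, and this is why exceptional curves can survive.

\subsection{Quantitative and structural questions}
The classification uses dimension three through the fact that a curve has just two
normal null lines at a point. For $d\geqslant4$ there are infinitely many, and
\eqref{eq:divides} has no direct analogue. We leave the following questions open.
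\begin{itemize}
\item Is every Pythagorean curve in $\R^d$ rational? If so, the two counts in
Section~\ref{sec:count} would give $\cI(d,N)=N^{o(1)}$ in every dimension.
\item Can a M\"obius image of $K_6$ or $K_{10}$ contain more than $(\log N)^{O(1)}$
points of an integer distance set of diameter $N$? Both curves are needed in
Corollary~\ref{cor:rational}, but we do not know whether they are needed in
Theorem~\ref{thm:structure}.
\item In the plane, a large set has only $O((\log\log N)^2)$ points off its line or
circle \cite{GIP}. Can the exceptional set in Theorem~\ref{thm:structure} be reduced in
the same way?
\end{itemize}

\end{document}
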